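\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
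\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}
\begin{center}
{\Large\bf On the kernel of the monodromy representation of hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\scriptsize\tableofcontents}

\section{Introduction}

Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2n$. Its cohomology is acted upon by the monodromy of families of deformations of $X$. When $X$ is projective, it is also acted upon by the autoequivalences of the bounded derived category $D(X)$. In \cite{M1}, Markman related autoequivalences of a K3 surface to monodromy operators of its moduli spaces of sheaves. His basic example is a reflection, which arises both from a spherical twist and from a half-turn about a hyperplane in the period domain. The images of these actions have since been studied at length \cite{M2,Ta,Be}. The present paper concerns their kernels.

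The case of a K3 surface with a smooth rational curve $\Sigma$ shows what to expect. The square of the spherical twist along $\cO_\Sigma$ acts trivially on cohomology, but it has infinite order. A full turn about the hyperplane $\Sigma^\perp$ gives a squared Dehn twist. It is smoothly isotopic to the identity, but in general not symplectically \cite{Se2,Se3}. Bridgeland's conjecture \cite{Br} and mirror symmetry predict that the derived and the symplectic kernel are both governed by the fundamental group of the complement of an infinite arrangement of hyperplanes. In particular, each hyperplane should have a \emph{winding number}, which is a homomorphism to $\Z$.

We construct such winding numbers in all dimensions, without assuming that $X$ is of a known deformation type. Theorem \ref{thm-derived} treats the group of autoequivalences acting trivially on cohomology. For every projective $X$ with $n\geq2$, this group surjects onto a free abelian group of infinite rank. Each line bundle $L$ has a winding number, and these are dual to the $\mathbb P^n$-twists of Huybrechts and Thomas \cite{HT}. In particular, the group is never finitely generated. Theorem \ref{thm-symplectic} is the symplectic counterpart. For every K\"ahler form on $X$, provided $b_2(X)\geq5$, the symplectic isotopy class of the monodromy along a loop determines the winding number of the loop about every wall. For rational K\"ahler classes on manifolds of $K3^{[n]}$-type, the symplectic monodromy group is therefore infinitely generated, although it is smoothly trivial.

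The closest earlier results are for surfaces. Bayer and Bridgeland determined the autoequivalence group of a K3 surface of Picard rank one, using stability conditions \cite{BB}. Sheridan and Smith found infinitely generated symplectic Torelli groups of K3 surfaces, using mirror symmetry \cite{SS}. Smirnov found many more, using Seiberg--Witten invariants and Kronheimer's method \cite{Sm,Kr}. In higher dimensions, the results known to me concern one or two twists at a time \cite{Se2,HT,HK}. Our proofs use neither stability conditions, nor mirror symmetry, nor gauge theory.

On the derived side we follow an idea of Huybrechts, Macr\`i and Stellari \cite{HMS}, and deform a Fourier--Mukai kernel to a general fibre with very few sheaves. We deform the complex structure and a gerbe together. The kernel then becomes acyclic at a general point, and its determinant is a function of the deformation parameters. The winding numbers are orders of vanishing of this function.

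On the symplectic side we perturb the class of the form, as in \cite{Kr,Se3}. If a loop has trivial monodromy, we obtain two Hamiltonian fibrations over $S^2$, one on each side of a wall. An argument in the style of \cite{LMP,Mc} shows that the degree two intersection form of each is that of a product. On the other hand, the two fibrations differ by flops of the kind studied in \cite{M1}, and we show that such a flop always changes the intersection form.

These results fall short of the full predictions. We do not find generators for the derived kernel. We prove injectivity of the symplectic monodromy only modulo commutators. We also do not show that the \emph{whole} symplectic Torelli group is infinitely generated.

\medskip
Section \ref{sec-statements} contains the precise statements. In section \ref{sec-twisted} we deform kernels, and in section \ref{sec-winding} we prove Theorem \ref{thm-derived}. Section \ref{sec-sphere} studies fibrations over $S^2$, and section \ref{sec-monodromy} deduces Theorem \ref{thm-symplectic}. Sections \ref{sec-sphere} and \ref{sec-monodromy} are independent of sections \ref{sec-twisted} and \ref{sec-winding}.

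\section{Statement of the main theorems}\label{sec-statements}

Denote by $q$ the Beauville--Bogomolov form on $H^2(X)$, and by $(\ ,\ )$ its bilinear form. It has signature $(3,b_2-3)$, and $\int_X\eta^{2n}=c_Xq(\eta)^n$ for a constant $c_X>0$.

Assume first that $X$ is projective. Let $\cT(X)$ be the group of isomorphism classes of $\C$-linear exact autoequivalences of $D(X)$ which act as the identity on $H^*(X,\Q)$. Let $\tau_0$ span $H^2(X,\cO_X)$. The $\mathbb P^n$-twist $T_{\cO}$ is the functor with kernel
\begin{equation}\label{eq-twist}
\operatorname{Cone}\Big(\operatorname{Cone}\big(\cO_{X\times X}[-2]\xrightarrow{\ \tau_0\otimes1-1\otimes\tau_0\ }\cO_{X\times X}\big)\longrightarrow\cO_\Delta\Big).
\end{equation}
The last arrow is the unique extension of the restriction map. This functor belongs to $\cT(X)$ \cite{HT}. We identify a line bundle $L$ with the functor of tensoring by $L$, and set $T_L:=L\circ T_{\cO}\circ L^{-1}$.

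\begin{thm}\label{thm-derived}
Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $2n\geq4$. There is a homomorphism
\[
w=(w_L)\ :\ \cT(X)\longrightarrow\bigoplus_{L\in\Pic(X)}\Z
\]
with the following properties.
\begin{enumerate}
\item $w_L(T_M)$ is $1$ if $L\cong M$, and is $0$ otherwise.
\item $w_{L\otimes M}(M\circ\Phi\circ M^{-1})=w_L(\Phi)$.
\end{enumerate}
Consequently, the twists $T_L$ form a basis of a free direct summand of the abelianization of $\cT(X)$, and $\cT(X)$ is not finitely generated.
\end{thm}

Assume now that $b_2(X)\geq5$, with $X$ not necessarily projective. We recall the structure of the space of K\"ahler deformations of $X$. Let $\mathfrak M$ be the component of the moduli space of marked manifolds which contains $X$. It carries a universal family \cite{M3}. Let $\cK$ be the space of pairs consisting of a point of $\mathfrak M$ and a K\"ahler class on its fibre.

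Consider pairs $(\Pi,\kappa)$, where $\Pi\subset H^2(X,\R)$ is an oriented positive plane and $\kappa\in\Pi^\perp$ has positive square. The period map sends $\cK$ to one connected component $\Fl$ of the space of such pairs. Note that $\Fl$ is homotopy equivalent to $S^2$.

Let $\mathcal D\subset H^2(X,\Z)/\pm1$ be the set of primitive MBM classes. These are the classes of negative square whose hyperplanes bound K\"ahler cones \cite{AV1}. The \emph{wall} of $\delta\in\mathcal D$ is
\[
W_\delta:=\{(\Pi,\kappa)\in\Fl\ :\ \delta\perp\Pi,\ \ \delta\perp\kappa\}.
\]
It is a connected submanifold of real codimension three. The Torelli theorem and the description of the K\"ahler cone \cite{Ve,M2,AV1,AV2} show that the period map is a diffeomorphism
\begin{equation}\label{eq-torelli}
\cK\ \cong\ \Fl\setminus\bigcup_{\delta\in\mathcal D}W_\delta .
\end{equation}
The squares of the classes in $\mathcal D$ are bounded \cite{AV3}, so the walls form a locally finite family. Hence $\cK$ is simply connected.

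Fix a K\"ahler form $\omega$ on $X$, with class $\kappa$. The fibre of $\Fl$ over $\kappa$ is a contractible domain $\Omega_\kappa$ of type IV. Set $\mathcal D_\kappa:=\mathcal D\cap\kappa^\perp$. The fibre of $\cK$ over $\kappa$ is the complement $\Omega^0_\kappa$ of the connected complex hypersurfaces $\delta^\perp\subset\Omega_\kappa$, for $\delta\in\mathcal D_\kappa$. The winding numbers about these hypersurfaces give the abelianization map
\begin{equation}\label{eq-winding}
(m_\delta)\ :\ \pi_1(\Omega_\kappa^0)\longrightarrow\bigoplus_{\delta\in\mathcal D_\kappa}\Z .
\end{equation}

K\"ahler forms in a given class form a convex set. So we may equip the fibres of the universal family over $\cK$ with smoothly varying K\"ahler forms in the prescribed classes, extending $\omega$. Moser's theorem gives the \emph{symplectic monodromy}
\[
\mu\ :\ \pi_1(\Omega_\kappa^0)\longrightarrow\pi_0\Symp(X,\omega).
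\]
Its image maps trivially to $\pi_0\Diff(X)$, because $\cK$ is simply connected.

\begin{thm}\label{thm-symplectic}
Let $X$ be an irreducible holomorphic symplectic manifold with $b_2(X)\geq5$, and let $\omega$ be any K\"ahler form on $X$. The homomorphism \eqref{eq-winding} factors through $\mu$. Thus the abelianization of the image of $\mu$ is free, with basis the monodromies about the hypersurfaces $\delta^\perp$, $\delta\in\mathcal D_\kappa$.
\end{thm}

\begin{cor}\label{cor-infinite}
Suppose that $\kappa$ is rational. If $\mathcal D_\kappa$ is not empty, then the abelianization of the image of $\mu$ is free of infinite rank. This is always the case when $X$ is of $K3^{[n]}$-type.
\end{cor}

\section{Twisted deformations of autoequivalences}\label{sec-twisted}

In this section and the next, $X$ is projective and $n\geq2$. We construct a formal deformation of $X$ with two parameters, one for the complex structure and one for a gerbe. Proposition \ref{prop-kernel} shows that every element of $\cT(X)$ deforms along it. Proposition \ref{prop-support} shows that, along suitable arcs, no sheaf with positive-dimensional support does. Tensor products and restrictions of complexes are derived.

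\subsection{Review of semiregularity}

Let $G_0$ be a perfect complex on a smooth projective variety $Y$, with no self-extensions of negative degree. Consider lifts of $G_0$ to deformations of $Y$, possibly twisted by a deformation of the trivial gerbe. We use the following standard facts \cite{Li,Lo,To}.

Across a small extension with ideal $I$ there is an obstruction in $\Ext^2(G_0,G_0)\otimes I$. It is functorial in the extension. Lifts are unique up to isomorphism if $\Ext^1(G_0,G_0)=0$. Changing the gerbe by a class $c\in H^2(\cO_Y)\otimes I$ changes the obstruction by $\pm c\cdot\mathrm{id}$.

Buchweitz and Flenner \cite{BF1} defined the semiregularity map
\[
\sr\ :\ \Ext^2(G_0,G_0)\longrightarrow\bigoplus_p H^{p+2}(Y,\Omega_Y^p).
\]
It sends $c\cdot\mathrm{id}$ to $c\wedge\ch(G_0)$, for $c\in H^2(\cO_Y)$. Given an untwisted deformation of $Y$, we say that a class in $\bigoplus H^{2p}(Y,\C)$ is \emph{Hodge modulo $t^m$} if its horizontal extension over $\C[t]/t^m$ lies in $\bigoplus F^pH^{2p}$.

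\begin{thm}[Pridham \cite{Pr}]\label{thm-pridham}
Consider an untwisted deformation of $Y$ over $\C[t]/t^{m+1}$, and let $G$ be a lift of $G_0$ modulo $t^m$. Then $\ch(G_0)$ is Hodge modulo $t^m$. It is Hodge modulo $t^{m+1}$ if and only if $\sr$ annihilates the obstruction to lifting $G$.
\end{thm}

\begin{lemma}\label{lemma-semiregular}
Let $\cP_0\in D(X\times X)$ be the kernel of an element of $\cT(X)$. Then $\ch(\cP_0)=\ch(\cO_\Delta)$. The groups $\Ext^i(\cP_0,\cP_0)$ vanish for $i<0$ and for $i=1$, and $\sr$ is injective.
\end{lemma}

\begin{proof}
The Chern character of a kernel is determined by its action on cohomology. Since $\cP_0$ induces an equivalence, the Hochschild cohomology of the first factor maps isomorphically onto $\Ext^*(\cP_0,\cP_0)$. The vanishing follows from $H^1(\cO_X)=H^0(T_X)=0$.

Identify the target of $\sr$ with $HH_{-2}(X\times X)$. Then $\sr$ sends the image of $\xi\in HH^2(X)$ to the cap product $(\xi\otimes1)\cap\ch(\cP_0)$ \cite{BF2}; see also \cite{Pe}. The class $\ch(\cO_\Delta)\in HH_*(X)\otimes HH_*(X)$ is a non-degenerate tensor. So the cap product vanishes only if $\xi$ acts by zero on $HH_*(X)$. Capping with a holomorphic volume form is injective, and so $\xi=0$.
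\end{proof}

\subsection{A two-parameter deformation}

Set $V:=\C[[t]]$ and $R:=\C[[t,b]]$. Fix an ample line bundle $H$. The deformation space of $X$ is smooth, and is an open subset of the quadric $q=0$ in $\mathbb PH^2(X,\C)$. Choose local coordinates on it, the first of which cuts out $c_1(H)^\perp$. Substitute $t$ for the first coordinate, and choose the others in $tV$ so that all of them are algebraically independent.

We get a formal deformation $\fX\to\operatorname{Spf}V$. Its period $\sigma_t\in H^2(X,\C)\otimes V$ is Zariski dense in the quadric, and $H$ is obstructed at first order.

The $V$-module $H^2(\fX,\cO)$ is free of rank one. Let $\tau$ be a \v Cech cocycle which generates it and lifts $\tau_0$. Given an element $\beta$ of the maximal ideal of a complete local $V$-algebra, a \emph{$\beta$-twisted} sheaf is a sheaf twisted by the cocycle $\exp(\beta\tau)$.

Lift the transition functions of a line bundle $L$ to $\fX$, and take the logarithm of their coboundary. This shows that $L$ lifts to a $b_L$-twisted line bundle $\cL$, for a unique $b_L\in tV$. We have $b_{L\otimes M}=b_L+b_M$. If $b_L=0$, then $(\sigma_t,c_1(L))=0$, and so $L$ is trivial. Hence the series $b_L$ are pairwise distinct. The series $b_H$ has order one, and we change the parameter so that $b_H=t$.

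\begin{prop}\label{prop-kernel}
The kernel $\cP_0$ of any $\Phi\in\cT(X)$ lifts to a $(-b,b)$-twisted perfect complex $\cP$ on the base change of $\fX\times_V\fX$ to $R$. The lift is unique up to isomorphism, and the same holds over every quotient of $R$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{lemma-semiregular}. The class $\ch(\cO_\Delta)$ is Hodge to all orders on $\fX\times_V\fX$. So Theorem \ref{thm-pridham} and Lemma \ref{lemma-semiregular} show that the kernel of every element of $\cT(X)$ lifts over $b=0$.

Apply this to $H^{-k}\circ\Phi\circ H^k$, and tensor the lift with $\cH^{-k}\boxtimes\cH^k$, where $\cH$ is the $t$-twisted lift of $H$. We conclude that $\cP_0$ lifts over the line $b=kt$, for every $k\in\Z$.

Let $\fm$ be the maximal ideal of $R$, and suppose that $\cP_0$ lifts modulo $\fm^m$. The next obstruction is a homogeneous polynomial $o(t,b)$ of degree $m$, with coefficients in $\Ext^2(\cP_0,\cP_0)$. Restrict to the line $b=kt$. By uniqueness, our lift agrees there, modulo $t^m$, with a lift that exists to all orders. Hence $o(1,k)=0$ for every integer $k$, and $o=0$.
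\end{proof}

Uniqueness has two consequences. The lift of a composition is the convolution of the lifts. The lift of $M\circ\Phi\circ M^{-1}$ is
\begin{equation}\label{eq-conjugation}
(\mathcal M^{-1}\boxtimes\mathcal M)\otimes\cP(t,b-b_M),
\end{equation}
where $\mathcal M$ is the twisted lift of $M$.

\subsection{Supports of twisted sheaves}

The subspaces of classes on $X$ which are Hodge modulo $t^m$ decrease with $m$. Choose $m_0\geq1$ from which on they are constant. We call $\beta\in tV$ \emph{admissible} if
\[
m_0\ \leq\ \ord_t(\beta-b_L)\ <\ \infty
\]
for some line bundle $L$. If $\beta$ is admissible, then so is $-\beta$.

\begin{prop}\label{prop-support}
Let $\beta$ be admissible, and let $F$ be a $\beta$-twisted coherent sheaf on $\fX$ which is flat over $V$. Then $F_0:=F/tF$ has finite support.
\end{prop}

\begin{proof}
After tensoring with $\cL^{-1}$, we may assume that $\beta=ct^m+\cdots$, with $c\neq0$ and $m\geq m_0$. The sheaf $F/t^mF$ is untwisted. So $\ch(F_0)$ is Hodge modulo $t^m$, and hence to all orders.

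The sheaf $F/t^mF$ has a twisted lift to the next order. Its obstruction to an untwisted lift is therefore $\pm c\tau_0\cdot\mathrm{id}$. Theorem \ref{thm-pridham} gives $\tau_0\wedge\ch(F_0)=0$.

Suppose that $F_0$ has dimension $d>0$, and let $Z$ be its support cycle in that dimension. The class $[Z]$ is the first term of $\ch(F_0)$. It is thus Hodge to all orders, and $\bar\sigma_0\wedge[Z]=0$. By complex conjugation, $\sigma_0\wedge[Z]=0$ as well.

We now use Fujiki's argument. Set $g(\eta):=\int_Z\eta^d$. For $2a>d$, the class $[Z]\sigma_t^a$ lies in $F^{2n-d+2a}$, and $2n-d+2a>2n$. Hence $\int_Z\sigma_t^a\eta^{d-a}=0$ for all $\eta\in H^2(X,\C)$. Since $\sigma_t$ is Zariski dense, all derivatives of $g$ of order less than $d/2$ vanish along the quadric. So $q^{\lceil d/2\rceil}$ divides $g$.

Now $g$ has degree $d$ and is positive on ample classes. Hence $d$ is even, and $g$ is a non-zero multiple of $q^{d/2}$. This contradicts the equality $g(\sigma_0+\bar\sigma_0)=0$.
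\end{proof}

\section{Winding numbers of autoequivalences}\label{sec-winding}

We first attach a homomorphism $\rho_\beta:\cT(X)\to\Z$ to each admissible $\beta$. The winding number $w_L$ will measure the growth of $\rho_\beta$ as $\beta$ approaches $b_L$.

\subsection{An additive Euler characteristic}

A complex of $V$-modules is \emph{torsion} if its total cohomology has finite length. We then write $\chi$ for the alternating sum of the lengths.

Fix an admissible $\beta$, and let $G$ be a $(\pm\beta)$-twisted perfect complex on $\fX$. Let $T^i$ be the $t$-torsion subsheaf of the $i$-th cohomology sheaf of $G$, and let $F^i$ be the flat quotient. By Proposition \ref{prop-support}, the union of the supports of the $F^i$ consists of finitely many curves, finite over $V$. We call it the \emph{horizontal support} of $G$. Set
\[
r(G):=\sum_i(-1)^i\,\mathrm{length}_{\xi}(T^i),\qquad d(G):=\chi(X,G_0),
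\]
where $\xi$ is the generic point of $X$ and $G_0$ is the restriction of $G$ to $X$. The restriction of a $t$-torsion sheaf has class zero in $K(X)$. So $[G_0]=\sum(-1)^i[F^i_0]$ is the class of a zero-cycle of degree $d(G)$.

\begin{lemma}\label{lemma-pairing}
Let $G$ be $\beta$-twisted and let $G'$ be $(-\beta)$-twisted. The complex $R\Gamma(G\otimes G')$ is torsion if and only if the two horizontal supports have no common component. In that case,
\[
\chi\big(R\Gamma(G\otimes G')\big)=r(G)\,d(G')+d(G)\,r(G').
\]
\end{lemma}

\begin{proof}
The support of $G\otimes G'$ is the intersection of the two supports. Modulo $t$-torsion, global sections are exact and faithful on sheaves whose support is finite over $V$. This proves the first assertion.

Both sides of the formula are additive with respect to the sheaves $T^i$ and $F^i$, and likewise for $G'$. If $G$ is a sheaf killed by $t$, then $d(G)=0$, and the left side is $\chi(X,G\otimes G'_0)=\operatorname{rank}(G)\,d(G')$. The case in which $G'$ is killed by $t$ is symmetric.

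It remains to treat two flat sheaves. The right side is then zero. The left side is a sum of intersection multiplicities of one-dimensional modules over regular local rings of dimension $2n+1>2$, which contain a field. These vanish by Serre's theorem \cite[Ch.~V]{Ser}.
\end{proof}

Let $\Phi\in\cT(X)$, and let $\cP^\beta$ be the restriction of its lift to $b=\beta$. Given sections $x,y$ of $\fX\to\operatorname{Spf}V$, we denote the restrictions of $\cP^\beta$ to $x\times\fX$, $\fX\times y$ and $x\times y$ by $\cP^\beta_{x,\bullet}$, $\cP^\beta_{\bullet,y}$ and $\cP^\beta_{x,y}$. The gerbe is trivial along a section.

\begin{lemma}\label{lemma-rho}
There exist sections $x,y$ for which $\cP^\beta_{x,y}$ is torsion. The integer
\[
\rho_\beta(\Phi):=\chi(\cP^\beta_{x,y})
\]
does not depend on their choice, and $\rho_\beta:\cT(X)\to\Z$ is a homomorphism.
\end{lemma}

\begin{proof}
Given $x$, the complex $\cP^\beta_{x,y}$ is torsion for every $y$ disjoint from the horizontal support of $\cP^\beta_{x,\bullet}$. The same holds with the two factors exchanged. Whenever $\cP^\beta_{x,y}$ is torsion, Lemma \ref{lemma-pairing}, applied with the structure sheaf of a section, gives
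\[
r(\cP^\beta_{x,\bullet})=\chi(\cP^\beta_{x,y})=r(\cP^\beta_{\bullet,y}).
\]
For any two sections $x,x'$, there is a section $y$ that works for both. So $r(\cP^\beta_{x,\bullet})$ and $r(\cP^\beta_{\bullet,y})$ are equal to a single integer, for all $x$ and $y$. We also have $d(\cP^\beta_{x,\bullet})=d(\cP^\beta_{\bullet,y})=1$, because $\ch(\cP_0)=\ch(\cO_\Delta)$.

Let $\cQ$ be the lift of $\Psi\in\cT(X)$. Choose $x$ and $z$ so that the restriction to $x\times z$ of the convolution of $\cP^\beta$ and $\cQ^\beta$ is torsion. By base change, this restriction is $R\Gamma(\cP^\beta_{x,\bullet}\otimes\cQ^\beta_{\bullet,z})$. Lemma \ref{lemma-pairing} gives $\rho_\beta(\Psi\circ\Phi)=\rho_\beta(\Phi)+\rho_\beta(\Psi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-derived}}

\noindent{\bf Step I: The determinant.}
Let $\Phi\in\cT(X)$. Choose sections $x,y$ such that the perfect complex of $R$-modules $C:=\cP_{x,y}$ is acyclic over the fraction field of $R$. Such sections exist, by Lemma \ref{lemma-rho} for any one admissible $\beta$. The ring $R$ is factorial. Set
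\[
D:=\prod_{(p)}p^{\,e(p)},\qquad e(p):=\sum_i(-1)^i\,\mathrm{length}\,H^i(C)_{(p)},
\]
where $(p)$ runs over the primes of height one. Define
\[
w_L(\Phi):=e(b-b_L).
\]
The primes $(b-b_L)$ are pairwise distinct, so only finitely many $w_L(\Phi)$ are non-zero.

\medskip
\noindent{\bf Step II: Additivity.}
Up to a unit, $D$ is the determinant of the generically acyclic complex $C$, and its formation commutes with base change \cite{KnM}. Fix $L$, and set $\beta_m:=b_L+t^m$. For $m\gg0$, the series $\beta_m$ is admissible, and $C$ is acyclic at the prime $(b-\beta_m)$. Hence
\[
\rho_{\beta_m}(\Phi)=\ord_tD(t,\beta_m(t)).
\]
Write $D=(b-b_L)^{w_L(\Phi)}D_1$. The numerator and denominator of $D_1$ do not vanish identically on $b=b_L$. So $\ord_tD_1(t,\beta_m(t))$ is constant for $m\gg0$, and
\[
w_L(\Phi)=\lim_{m\to\infty}\frac{\rho_{\beta_m}(\Phi)}{m}.
\]
Lemma \ref{lemma-rho} now shows that $w_L(\Phi)$ is independent of $x$ and $y$, and that $w_L$ is a homomorphism. Property (2) follows from \eqref{eq-conjugation}.

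\medskip
\noindent{\bf Step III: The twist $T_{\cO}$.}
By property (2), it suffices to prove property (1) for $M=\cO_X$. Let $U\subset X\times X$ be the complement of the diagonal. On $U$, the kernel \eqref{eq-twist} has two cohomology sheaves, in degrees $-1$ and $0$. Both are isomorphic to $\cO_U$. Choose disjoint sections $x$ and $y$. A minimal free model of $\cP_{x,y}$ is then
\[
R\xrightarrow{\ D\ }R,
\]
in degrees $-1$ and $0$, with $D\in\fm$. We claim that $D$ is a unit times $b$.

Formula \eqref{eq-twist} makes sense on $\fX\times_V\fX$, with $\tau$ in place of $\tau_0$. By uniqueness, it defines the restriction of $\cP$ to $b=0$. The class $\tau\otimes1-1\otimes\tau$ restricts to zero on the section $x\times y$. Hence $D(t,0)=0$, and $b$ divides $D$.

It remains to show that the coefficient of $b$ in $D$ is not zero. Restrict $\cP$ to $t=b^2=0$. Locally on $U$, this restriction is a complex of two line bundles with differential $bu$. The function $u$ is the connecting homomorphism between the two cohomology sheaves of $\cP_0$. It is thus defined on all of $U$, and so it is constant.

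Suppose that $u=0$. The cohomology sheaf in degree zero is then a twisted line bundle lifting $\cO_U$. So the class $1\otimes\tau_0-\tau_0\otimes1$ of the gerbe vanishes in $H^2(U,\cO_U)$. But the diagonal has codimension $2n\geq4$, and so $H^2(X\times X,\cO)\to H^2(U,\cO)$ is injective. This contradiction proves the claim.

We conclude that $w_{\cO}(T_{\cO})=1$, and that $w_L(T_{\cO})=0$ for all other $L$. In particular $w$ is surjective. Its target is free, so the induced map on the abelianization is split by the classes of the $T_L$. Finally, $\Pic(X)$ is infinite. \qed

\section{Fibrations over the two-sphere}\label{sec-sphere}

We now work in the setting of Theorem \ref{thm-symplectic}. In section \ref{sec-invariant} we define an invariant of smooth bundles over $S^2$ with fibre $X$. It vanishes for Hamiltonian fibrations (Proposition \ref{prop-hamiltonian}). It does not vanish for the bundle over a sphere linking a wall (Proposition \ref{prop-link}).

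\subsection{A polynomial invariant}\label{sec-invariant}

Let $N\to S^2$ be a smooth bundle, with one fibre identified with $X$. Let $\varphi\in H^2(N,\R)$ be the class of a fibre. Since $H^1(X)=0$, there is a linear section $\eta\mapsto\tilde\eta$ of the restriction map $H^2(N,\R)\to H^2(X,\R)$. Set
\[
f_N(\eta):=\int_N\tilde\eta^{\,2n+1}.
\]
Replacing $\tilde\eta$ by $\tilde\eta+\ell(\eta)\varphi$ adds $(2n+1)c_X\,\ell\,q^n$ to $f_N$. We therefore get a well-defined class $[f_N]$ in the real vector space
\[
\mathbb V:=\{\text{forms of degree }2n+1\text{ on }H^2(X,\R)\}\big/\{\ell\,q^n:\ell\text{ linear}\}.
\]
A bundle over $S^2\vee S^2$ also admits such a section, and so $[f_N]$ is additive in $N$. Consequently, a bundle with fibre $X$ over a simply connected space $B$ defines a homomorphism
\[
[f]\ :\ H_2(B,\Z)=\pi_2(B)\longrightarrow\mathbb V.
\]

\subsection{Hamiltonian fibrations}

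McDuff proved splitting theorems for the cohomology ring of a Hamiltonian fibration, under hypotheses on the Gromov--Witten invariants of the total space \cite{Mc}. In our situation those invariants need not vanish, even in fibre classes. The following statement places no condition on them.

\begin{prop}\label{prop-hamiltonian}
Let $N\to S^2$ be a symplectic fibration, whose fibre is a deformation of $X$ with a K\"ahler form. Then $[f_N]=0$.
\end{prop}

\begin{proof}
The fibre is simply connected. So the fibration is Hamiltonian, and $N$ has a symplectic form extending the forms on the fibres. We use the genus zero Gromov--Witten invariants of $N$ and their standard properties \cite{FO,Mc}. The fibre has no such invariants in non-zero classes, since it deforms to a K\"ahler manifold without curves.

\medskip
\noindent{\bf Step I: Three operators.}
Let $*$ be the quantum product of $N$, with Novikov symbols $e^A$, for $A\in H_2(N)$. Only classes with $\varphi\cdot A\geq0$ contribute. Write $*=\sum_{k\geq0}*_k$, where $*_k$ collects the classes with $\varphi\cdot A=k$. We use two facts from \cite{Se1,LMP,Mc}.

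First, suppose that $A\neq0$ and $\varphi\cdot A=0$. An invariant in class $A$ with an insertion divisible by $\varphi$ is a sum of invariants of the fibre. So it vanishes.

Second, the one-point invariants of the classes $A$ with $\varphi\cdot A=1$ define the Seidel element. It is invertible in the quantum cohomology of the fibre, which here is the ordinary cohomology ring with Novikov coefficients. The Seidel element is homogeneous in cohomological degree, since $c_1(X)=0$. Being invertible, it has degree zero. This says that
\[
\mathfrak s:=\sum_{\varphi\cdot A=1}\langle\mathrm{pt}\rangle_A\,e^A\ \neq\ 0 .
\]

Fix $\eta\in H^2(N,\R)$, and set $v:=\int_N\varphi\,\eta^{2n}$. Define operators, linear over the Novikov ring, by
\[
M(a):=\eta*_0a,\qquad S(a):=\varphi*_1a,\qquad S'(a):=\eta*_1a .
\]
Let $\partial$ be the derivation given by $\partial e^A=(\eta\cdot A)e^A$. The divisor axiom gives $\varphi*_0a=\varphi a$. It also gives $S'(a)=\partial\big(S(a)\big)$ for $a\in H^*(N,\R)$.

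Take the parts of degree zero and one in the identity $\eta*(\varphi*a)=\varphi*(\eta*a)$. Together with the first fact above, they give
\begin{align}
M(\varphi a)&=\varphi M(a)=\varphi\eta a,\label{eq-degree-zero}\\
SM-MS&=S'\varphi-\varphi S'.\label{eq-degree-one}
\end{align}

\medskip
\noindent{\bf Step II: Restriction to the fibre.}
Apply \eqref{eq-degree-one} to $\varphi a$, and multiply by $\varphi$. Since $\varphi^2=0$, we get $\varphi S(\varphi\eta a)=\varphi\eta\,S(\varphi a)$. Hence, for $0\leq k\leq2n$,
\[
\int_N\varphi\,\eta^{2n-k}S(\varphi\eta^k)=\int_N\varphi\,\eta^{2n}S(\varphi)=v\,\mathfrak s .
\]
The last equality is the divisor axiom. Applying $\partial$ gives
\begin{equation}\label{eq-derivative}
\int_N\varphi\,\eta^{2n-k}S'(\varphi\eta^k)=v\,\partial\mathfrak s .
\end{equation}

\medskip
\noindent{\bf Step III: The top power.}
We have $S(1)=0$. So \eqref{eq-degree-one} implies
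\[
SM^{2n+1}(1)=\sum_{k=0}^{2n}M^{2n-k}\,(S'\varphi-\varphi S')\,M^k(1).
\]
The operator $M$ raises degrees by two, as $c_1(N)$ vanishes on fibre classes. Thus $M^{2n+1}(1)=\mathfrak f\cdot\mathrm{pt}$, where $\mathfrak f$ is the sum of $\int_N\eta^{2n+1}$ and terms of positive area.

Multiply the displayed identity by $\varphi$ and integrate. Using \eqref{eq-degree-zero} and \eqref{eq-derivative}, we obtain
\[
\mathfrak f\,\mathfrak s=(2n+1)\,v\,\partial\mathfrak s .
\]
Let $A_0$ be a class of least area with a non-zero coefficient in $\mathfrak s$. It does not depend on $\eta$. Comparing the coefficients of $e^{A_0}$ gives
\[
\int_N\eta^{2n+1}=(2n+1)\,v\,(\eta\cdot A_0).
\]
So $f_N=0$, if the lifts $\tilde\eta$ are normalized by $\tilde\eta\cdot A_0=0$.
\end{proof}

\subsection{The sphere linking a wall}

Let $\delta\in\mathcal D$. Choose a small three-ball in $\Fl$ which is transversal to $W_\delta$ and misses the other walls. Its boundary defines a class $\lambda_\delta\in H_2(\cK,\Z)$. Up to sign, this class does not depend on the ball. Indeed, $W_\delta$ is connected, and the other walls meet it in codimension three.

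\begin{prop}\label{prop-link}
The element $[f](\lambda_\delta)\in\mathbb V$ is not zero.
\end{prop}

\begin{proof}
{\bf Step I: Two families.}
Choose an integral class $h\in\delta^\perp$ of positive square, and a very general plane $\Pi_0$ with $(\Pi_0,h)\in W_\delta$. As $b_2\geq5$, the rational classes orthogonal to $\Pi_0$ are spanned by $h$ and $\delta$. In particular, the point $(\Pi_0,h)$ lies on no other wall.

Let $\{\Pi_s\}$, $s\in\mathbb D$, be a small holomorphic disc in $\Omega_h$, transversal to $\delta^\perp$ at $\Pi_0$. Fix a small $\epsilon>0$. Let $\kappa_r(s)$ be the orthogonal projection of $h+r\delta$ to $\Pi_s^\perp$. The points $(\Pi_s,\kappa_r(s))$, for $|r|\leq\epsilon$, form a three-ball transversal to $W_\delta$.

By \eqref{eq-torelli}, the two ends $r=\pm\epsilon$ of this ball define holomorphic families $\cX_\pm\to\mathbb D$. They are isomorphic over the punctured disc, because for $s\neq0$ the classes $\kappa_r(s)$ all lie in one K\"ahler cone. The bundle $N$ over the linking sphere is obtained by gluing $\cX_+$ and $\cX_-$ along their boundaries.

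The special fibres $X_\pm$ are projective, and $h\pm\epsilon\delta$ is K\"ahler on $X_\pm$. The class $h$ is nef and big on $X_\pm$, but not ample. It is ample on the other fibres. By the base point free theorem and Kawamata--Viehweg vanishing, a multiple of $h$ defines bimeromorphic contractions $\cX_\pm\to\cY_\pm$, after shrinking $\mathbb D$. Here $\cY_\pm$ is normal and projective over $\mathbb D$.

The graphs of the isomorphisms between the fibres over $s\neq0$ are isolated points in the fibres of the relative Hilbert scheme of $\cY_+\times_{\mathbb D}\cY_-$. So they lie on a component which is finite over $\mathbb D$. The isomorphism over the punctured disc thus extends to a bimeromorphic map $\cX_+\dashrightarrow\cX_-$. It is an isomorphism in codimension one, since both canonical bundles are trivial. Hence the section rings of $h$ agree, and $\cY_+=\cY_-=:\cY$.

Let $\Sigma\subset\cY$ be the locus over which at least one of the two contractions is not an isomorphism. It is a non-empty proper subvariety of the special fibre $Y_0$. Set $z:=\dim\Sigma$, so that $z<2n$. Resolve the bimeromorphic map by blowing up $\cX_+$ over $\Sigma$. We get a manifold $\cW$ with morphisms $p_\pm:\cW\to\cX_\pm$.

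\medskip
\noindent{\bf Step II: The polynomial on the plane of $h$ and $\delta$.}
Represent $h$ on both families by a form pulled back from $\cY$. Represent $\delta$ by closed forms on $\cX_\pm$ which agree near the boundary, and let $\delta_\pm$ be their pullbacks to $\cW$.

The compactly supported class of $\delta_+-\delta_-$ is a real combination of the components of the special fibre of $\cW$. We may alter the lift of $\delta$ to $N$ by a multiple of $\varphi$. So we may assume that $\delta_+-\delta_-=-E$, where $E$ is a $p_+$-exceptional $\R$-divisor.

The class $\pm\delta$ is ample on the fibres of $X_\pm\to Y_0$. Hence $-E$ is $p_+$-nef. By the negativity lemma \cite[Lemma 3.39]{KM}, $E$ is effective, and each fibre of $p_+$ which meets $E$ is contained in its support.

We have
\begin{align}
f_N(h+r\delta)&=\int_{\cW}\big((h+r\delta_+)^{2n+1}-(h+r\delta_-)^{2n+1}\big)\notag\\
&=-\sum_{k\geq1}\binom{2n+1}{k}r^k\int_Eh^{2n+1-k}\sum_{i+j=k-1}\delta_+^i\delta_-^j.\label{eq-expansion}
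\end{align}
The divisor $E$ lies over $\Sigma$, and so $h^{z+1}$ vanishes on it. Thus \eqref{eq-expansion} is divisible by $r^{2n+1-z}$, and in particular by $r^2$. A polynomial $\ell(h+r\delta)\,q(h+r\delta)^n$, with $\ell$ linear, is divisible by $r^2$ only if it is zero. It therefore suffices to show that the coefficient of $r^{2n+1-z}$ in \eqref{eq-expansion} does not vanish.

\medskip
\noindent{\bf Step III: The leading coefficient.}
We first show that
\begin{equation}\label{eq-positive}
\int_Eh^z(\delta_+-\delta_-)^{2n-z}>0 .
\end{equation}
For $a\gg0$, the class $ah+\delta_+-\delta_-$ is the pullback of an ample class on $X_+\times X_-$. So every component of $E$ contributes a non-negative number. The contribution is positive if the component dominates a $z$-dimensional component of $\Sigma$ and is generically finite over its image in $X_+\times X_-$.

Let $y$ be a general point of a $z$-dimensional component of $\Sigma$. Suppose that $\cX_+\dashrightarrow\cX_-$ is a morphism over a neighbourhood of $y$. Being small, with smooth target, it is then an isomorphism there. So $\delta$ and $-\delta$ are both ample on a fibre of positive dimension, which is absurd.

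Hence the normalized graph is not isomorphic to $\cX_+$ over $y$. As $\cX_+$ is smooth, the graph has an exceptional divisor over $\cX_+$ whose image in $\cY$ contains $y$. Its strict transform $E_1\subset\cW$ has both of the required properties. The fibre of $p_+$ through a general point of $E_1$ contains a curve which $p_-$ does not contract, and $E$ is negative on that curve. So this fibre lies in the support of $E$, and $E_1$ occurs in $E$ with a positive coefficient. This proves \eqref{eq-positive}.

The morphisms $X_\pm\to Y_0$ are symplectic resolutions, and so they are semismall \cite{Ka}. Over a general point of a $z$-dimensional component of $\Sigma$, their fibres thus have dimension at most $c:=n-z/2$. It follows that
\[
\int_Eh^z\delta_+^i\delta_-^j=0\qquad\text{if }i+j=2c\text{ and }(i,j)\neq(c,c).
\]
By \eqref{eq-positive}, $c$ is an integer and $\int_Eh^z\delta_+^c\delta_-^c\neq0$. The coefficient of $r^{2n+1-z}$ in \eqref{eq-expansion} is $-\binom{2n+1}{z}$ times this number.
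\end{proof}

\section{Symplectic monodromy about the walls}\label{sec-monodromy}

We combine the two propositions of the previous section. The point is that a symplectic isotopy survives a small change of the cohomology class, whereas all but one of the walls can be avoided by such a change.

\begin{proof}[Proof of Theorem \ref{thm-symplectic}]
Let $\gamma$ be a loop in $\Omega^0_\kappa$ with $\mu(\gamma)=1$, and let $\delta\in\mathcal D_\kappa$. We must show that $m_\delta(\gamma)=0$.

\medskip
\noindent{\bf Step I: Two discs.}
The loop $\gamma$ bounds a disc $D_1\to\Omega_\kappa$, since $\Omega_\kappa$ is contractible. Trivialize the bundle $\Fl$ over a small ball $U\subset H^2(X,\R)$ centred at $\kappa$. We get a map $D_1\times U\to\Fl$. After shrinking $U$, it sends $\gamma\times U$ into $\cK$, and its image meets only finitely many walls.

Since $\mu(\gamma)=1$, the symplectic fibration over $\gamma$ extends to a symplectic fibration over an abstract disc $D_0$. Form the space
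\[
B:=\cK\ \cup_{\gamma\times U}\ (D_0\times U).
\]
It is simply connected, and the smooth universal family over $\cK$ extends over it.

For $\kappa'\in U$, consider the difference between the chosen K\"ahler forms over $\gamma\times\kappa'$ and those over $\gamma\times\kappa$. It is a family of closed forms in the class $\kappa'-\kappa$, and it tends to zero as $\kappa'\to\kappa$. A cut-off function extends it over $D_0$, with the same two properties. Non-degeneracy is an open condition. So, after shrinking $U$ again, the symplectic fibration over $\gamma\times\kappa'$ extends over $D_0\times\kappa'$, for every $\kappa'\in U$.

\medskip
\noindent{\bf Step II: Crossing one wall.}
Choose a point $\kappa_0\in U\cap\delta^\perp$ which is not orthogonal to the class of any other wall met by $D_1\times U$. Choose a short segment $I=[\kappa_-,\kappa_+]\subset U$ which crosses $\delta^\perp$ transversally at $\kappa_0$, and which misses the hyperplanes of those other classes.

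The ball $D_1\times I$ meets no wall other than $W_\delta$, and it meets $W_\delta$ only over $\kappa_0$. Its intersection number with $W_\delta$ is, up to sign, the winding number of $\gamma\times\kappa_0$ about $\delta^\perp$. The set $U\cap\delta^\perp$ is connected, so this winding number is $m_\delta(\gamma)$. Hence
\[
[\partial(D_1\times I)]=\pm\,m_\delta(\gamma)\,\lambda_\delta\qquad\text{in }H_2(\cK,\Z).
\]

The discs $D_1\times\kappa_\pm$ lie in $\cK$. So we have two spheres
\[
S_\pm:=(D_0\cup_\gamma D_1)\times\kappa_\pm
\]
in $B$. Each carries a symplectic fibration, and Proposition \ref{prop-hamiltonian} gives $[f](S_\pm)=0$.

The ball $D_0\times I$ is contained in $B$. Hence $[S_+]-[S_-]=\pm[\partial(D_1\times I)]$ in $H_2(B,\Z)$. We conclude that
\[
m_\delta(\gamma)\cdot[f](\lambda_\delta)=0
\]
in the real vector space $\mathbb V$. Proposition \ref{prop-link} now gives $m_\delta(\gamma)=0$.
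\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-infinite}]
By Theorem \ref{thm-symplectic}, it suffices to show that $\mathcal D_\kappa$ is infinite. The set $\mathcal D$ is invariant under the monodromy group, which has finite index in the isometry group of $H^2(X,\Z)$ \cite{Ve}. The stabilizer of the rational class $\kappa$ is therefore an arithmetic subgroup of $O(\kappa^\perp)$. The form on $\kappa^\perp$ is indefinite, of rank at least four. By Borel's density theorem, every line in $\kappa^\perp$ has an infinite orbit. So $\mathcal D_\kappa$ is either empty or infinite.

Let $X$ be of $K3^{[n]}$-type, and let $\mathbb U$ denote the hyperbolic plane. The lattice $H^2(X,\Z)$ is $\mathbb U^3\oplus E_8(-1)^2\oplus\langle2-2n\rangle$, with the last summand omitted if $n=1$. By Eichler's criterion, an isometry moves $\kappa$ into the span of one copy of $\mathbb U$ and the last summand. Hence $\kappa^\perp$ contains a class of square $-2$. Every such class belongs to $\mathcal D$, since up to sign it is the class of a prime exceptional divisor on a deformation of $X$ \cite{M4}.
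\end{proof}

\end{document}
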